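\documentclass[reqno,a4paper]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage[hidelinks]{hyperref}

\title[Sharp pinching for strict pseudoconvexity and finite type]{Sharp curvature pinching for strict pseudoconvexity and finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\newtheorem{thm}[corollary]{Theorem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[corollary]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Levi}{\mathcal{L}}
\newcommand{\Pk}{$(\mathrm{P}_\kappa)$}
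\DeclareMathOperator{\bis}{bis}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\bar}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study bounded domains of $\C^n$ carrying a complete Kähler metric whose holomorphic bisectional curvature lies between $-1$ and $-\kappa$ near the boundary.
We prove that complex curves have order of contact at most $1/\kappa$ with the boundary.
It follows that a smoothly bounded domain is strictly pseudoconvex if and only if it carries a complete Kähler metric whose holomorphic sectional curvature is negative and strictly $\frac34$-pinched near the boundary.
No convexity is assumed, and the constants are optimal in every dimension.
We also answer a question of Fornæss and Wold: a bounded $\mathcal C^{2,\alpha}$ domain whose squeezing function tends to $1$ at the boundary is strictly pseudoconvex.
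\end{abstract}

\maketitle

\section{Introduction}

\noindent The unit ball of $\C^n$ carries a complete Kähler metric of constant holomorphic sectional curvature $-1$, and its boundary is the model for strictly pseudoconvex hypersurfaces.
These two features persist together.
By a theorem of P. Klembeck \cite{Kle}, every smoothly bounded strictly pseudoconvex domain carries a complete Kähler metric whose curvature tensor $R$ approaches the complex hyperbolic tensor $R^0$ at the boundary.
One would like to reverse this implication, and more generally to read the CR geometry of the boundary from the curvature of the interior.

The aim of this paper is to do so for bounded domains of $\C^n$, under a pinching condition alone.
We write $H$ and $\bis$ for the holomorphic sectional and bisectional curvatures.
Throughout, $n\geq 2$.

\begin{mainthm}
Let $\Omega\subset\C^n$ be a bounded domain with $\mathcal C^2$ boundary, and let $\delta$ be the distance to $\partial\Omega$.
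Let $0<\kappa\leq\frac12$.
Assume that $\Omega$ carries a complete Kähler metric $g$ such that, outside a compact subset,
\[
H\geq -1\quad\text{and}\quad \bis\leq-\kappa .
\]
Then $\Omega$ is pseudoconvex, and for each $\varepsilon>0$ there is $c>0$ such that
\begin{equation}\label{eq:main}
|X|_g\geq c\,\delta(x)^{-\kappa+\varepsilon}\,|X|\qquad\text{for all } x\in\Omega,\ X\in T_x\Omega .
\end{equation}
Moreover:
\begin{enumerate}
\item Every germ of complex curve, singular or not, has order of contact at most $1/\kappa$ with $\partial\Omega$.
In particular, if $\partial\Omega$ is smooth, it has finite D'Angelo type, at most $1/\kappa$.
\item $\Omega$ is strictly pseudoconvex if $\partial\Omega$ is of class $\mathcal C^4$ and $\kappa>\frac14$.
The same holds if $\partial\Omega$ is of class $\mathcal C^{2,\alpha}$, with $0<\alpha\leq1$, and $\kappa>\frac1{2+\alpha}$.
\item If $\partial\Omega$ is smooth, the $\bar\partial$-Neumann problem on $(0,1)$-forms satisfies a subelliptic estimate of every order less than $\kappa$.
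\end{enumerate}
For every $n\geq2$, the exponent $\kappa$ in \eqref{eq:main}, the bound in (1) and the thresholds in (2) are optimal.
\end{mainthm}

The complex hyperbolic metric corresponds to $\kappa=\frac12$.
In terms of holomorphic sectional curvature, the result takes the form of a pinching theorem.

\begin{corollary}\label{cor:pinching}
A bounded domain of $\C^n$ with $\mathcal C^4$ boundary is strictly pseudoconvex if and only if it carries a complete Kähler metric with $-1\leq H\leq -h$ outside a compact subset, for some $h>\frac34$.
For $\mathcal C^{2,\alpha}$ boundaries, the same holds with $h>\frac12+\frac1{2+\alpha}$.
Both statements fail if equality is allowed in the condition on $h$.
\end{corollary}

Recall that the \emph{squeezing function} $s_\Omega(x)$ is the supremum of the $s>0$ for which some injective holomorphic map $f\colon\Omega\to\B$ into the unit ball has $f(x)=0$ and $s\B\subset f(\Omega)$.

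\begin{corollary}\label{cor:squeezing}
For a bounded domain $\Omega\subset\C^n$ with $\mathcal C^{2,\alpha}$ boundary, $0<\alpha\leq1$, the following are equivalent:
\begin{enumerate}
\item $\Omega$ is strictly pseudoconvex;
\item $s_\Omega(x)\to1$ as $x\to\partial\Omega$;
\item $\Omega$ carries a complete Kähler metric with $\|R-R^0\|_g\to0$ at $\partial\Omega$.
\end{enumerate}
In fact, there is $\varepsilon(n,\alpha)>0$ such that (1) holds as soon as $s_\Omega\geq1-\varepsilon(n,\alpha)$ near $\partial\Omega$.
\end{corollary}

The converse of Klembeck's theorem has been approached in two ways.
J. Bland \cite{Bla85} and A. Pinoy \cite{Pin1,Pin2} start from an abstract manifold and build a CR boundary at infinity.
In \cite{Pin2}, the manifold is almost Hermitian with a convex core, and the boundary is strictly pseudoconvex provided that $R-R^0$, $\nabla R$, $\nabla J$ and $\nabla^2J$ decay faster than $e^{-r}$.
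Here we consider the complementary case, in which the manifold is Kähler and is given as a domain.
This is a genuine assumption, since a negatively pinched simply connected Kähler manifold need not be a bounded domain \cite{OAI}.
In exchange, we need no convex core, no derivative of the curvature and no decay.

The second approach, which is closer to ours, is due to F. Bracci, H. Gaussier and A. Zimmer \cite{BGZ}, following \cite{Zim1,Zim2}.
For \emph{convex} domains, they proved that negatively pinched bisectional curvature forces a smooth boundary to have finite type.
They also proved that sufficiently tight holomorphic pinching forces a convex $\mathcal C^{2,\alpha}$ domain to be strictly pseudoconvex.
The Main Theorem removes convexity from both results and finds the optimal constants.

J. E. Fornæss and E. F. Wold \cite{FW} showed that the implication $(2)\Rightarrow(1)$ of Corollary~\ref{cor:squeezing} fails for $\mathcal C^2$ boundaries, and asked whether it holds for smoother ones.
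This was known for convex domains \cite{Zim1,Zim2}, at points of finite type in $\C^2$ \cite{JK}, and at $h$-extendible points \cite{Nik}.
To our knowledge, it was open for general smoothly bounded domains, even in $\C^2$.

These earlier results use a rescaling of the domain, which relies on convexity or on a finite type hypothesis.
We do not rescale.
We use instead a quantitative form of P. Yang's argument \cite{Yan} that the bidisc has no complete Kähler metric of negatively pinched bisectional curvature (see also \cite{SZ}).

The paper is organized as follows.
Section~\ref{sec:prelim} contains the notations and an outline of the proof.
In Section~\ref{sec:distance}, we bound the lengths of curves from below in terms of $\delta$.
In Section~\ref{sec:discs}, we construct families of holomorphic discs near the boundary.
The estimate \eqref{eq:main} is proven in Section~\ref{sec:metric}, see Theorem~\ref{thm:growth}.
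Section~\ref{sec:examples} gives the extremal examples.
The Main Theorem and its corollaries are deduced in Section~\ref{sec:boundary}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
The unit disc is $\D$.
The Hermitian product $\langle\cdot,\cdot\rangle$ of $\C^n$ is linear in its first variable, and $|\cdot|$ is the Euclidean norm.
For a Kähler metric $g$ on a domain, we write $|X|_g^2=\sum g_{i\bar j}X^i\bar{X^j}$, or $|X|_g(x)$ when the base point matters.
The closed $g$-ball of centre $x$ and radius $r$ is $B(x,r)$.
The Levi form of a function $u$ is $\Levi_u(X)=\sum u_{i\bar j}X^i\bar{X^j}$.

\subsubsection*{Curvature}
For $g$-unit vectors, $\bis(X,Y)=R(X,JX,Y,JY)$, with the sign chosen so that $H(X)=\bis(X,X)$ is a sectional curvature.
Both are extended to non-zero vectors by normalisation.
Let $f$ be a holomorphic map from a plane domain, and let $\xi$ be a nowhere vanishing holomorphic vector field along $f$.
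Then
\begin{equation}\label{eq:subharmonic}
\Delta\log|\xi|_g\geq-\bis(f',\xi)\,|f'|_g^2 ,
\end{equation}
because curvature decreases in holomorphic subbundles.

For unit vectors $X$ and $Y$, set $Z=X+e^{i\theta}Y$.
The mean over $\theta$ of $R(Z,JZ,Z,JZ)$ is $H(X)+H(Y)+4\bis(X,Y)$, and the mean of $|Z|_g^4$ is at least $4$.
This gives Berger's inequality
\begin{equation}\label{eq:berger}
-1\leq H\leq-h<0\quad\Longrightarrow\quad \bis\leq-\left(h-\tfrac12\right).
\end{equation}

\subsubsection*{The boundary}
Let $\Omega\subset\C^n$ be a bounded domain with $\mathcal C^2$ boundary.
We extend $\delta$ to the signed distance, positive in $\Omega$.
For some $d_0>0$, it is of class $\mathcal C^2$ with bounded second derivatives on $\{|\delta|<4d_0\}$.
We call $\U=\{0<\delta<4d_0\}$ the \emph{collar}.
The unit vector field $\nu=\nabla\delta$ is constant along normal lines, and
\begin{equation}\label{eq:taylor}
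\delta(y+\xi)=\delta(y)+\re\langle\xi,\nu(y)\rangle+\mathcal O(|\xi|^2)\qquad\text{if } |\delta(y)|\leq 2d_0,\ |\xi|<2d_0 .
\end{equation}

Let $\gamma$ be a non-constant holomorphic germ with $\gamma(0)\in\partial\Omega$, such that $\gamma-\gamma(0)$ vanishes to order exactly $m$.
Its \emph{order of contact} with $\partial\Omega$ is the supremum of the ratios $N/m$, where $N$ is a real number such that $\delta\circ\gamma=\mathcal O(|\zeta|^N)$.
The D'Angelo type of a smooth boundary is the supremum of these orders \cite{DA}.

\subsection{The pinching condition}
\begin{definition}
We say that $(\Omega,g)$ satisfies \Pk\ if it satisfies the assumptions of the Main Theorem.
\end{definition}

Until the end of Section~\ref{sec:metric}, we assume \Pk.
We take $d_0$ so small that the curvature bounds hold on $\U$.
Since $H$ determines the curvature tensor, the latter is bounded on $\Omega$.
The letters $c$ and $C$ denote positive constants which depend only on $(\Omega,g)$, unless otherwise stated.
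A point $x\in\Omega$ is \emph{near the boundary} if $\delta(x)$ is small enough.
By completeness, for fixed $R$, the maximum of $\delta$ on $B(x,R)$ tends to $0$ with $\delta(x)$.

Since $H\leq-\kappa$ on $\U$, Ahlfors' lemma gives
\begin{equation}\label{eq:ahlfors}
|f'(\zeta)|_g\leq\frac{C}{1-|\zeta|^2}\qquad\text{for every holomorphic map } f\colon\D\to\U .
\end{equation}
In particular, $|X|_g\leq C|X|/\delta$ near the boundary.

\begin{lemma}\label{lem:psc}
The domain $\Omega$ is pseudoconvex.
\end{lemma}

\begin{proof}
Suppose that the Levi form has a negative eigenvalue at $p\in\partial\Omega$.
Then there is a small holomorphic disc $f$ with $f(0)=p$ and $\delta\circ f\geq c|\zeta|^2$.
For small $t>0$, the disc $f+t\nu(p)$ lies in $\U$.
By \eqref{eq:ahlfors}, the $g$-distance between $p+t\nu(p)$ and $f(\frac12)+t\nu(p)$ stays bounded as $t\to0$.
This contradicts completeness.
\end{proof}

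By Oka's lemma, $-\log\delta$ is therefore plurisubharmonic on $\Omega$.

We shall also use quasi-coordinates.
A complete Kähler metric of bounded curvature is uniformly equivalent to one whose curvature has all its covariant derivatives bounded \cite{Shi}.
Such a metric has quasi-bounded geometry \cite[Theorem 9]{WY}.
Hence, for each $x\in\Omega$, there is a holomorphic map $\phi_x\colon2\B\to\Omega$ with
\begin{equation}\label{eq:charts}
\phi_x(0)=x,\qquad C^{-1}|Y|\leq|d\phi_x(Y)|_g\leq C|Y|\quad\text{for all tangent vectors } Y .
\end{equation}
As $\Omega$ is bounded, Cauchy's estimates for $\phi_x$ give
\begin{equation}\label{eq:euclid}
|X|\leq C|X|_g\qquad\text{on }\Omega .
\end{equation}
We precompose the maps $\phi_x$ with a fixed homothety, so that they are $\varepsilon_0$-Lipschitz for the Euclidean metrics.
Here $\varepsilon_0\ll d_0$ is a small constant which depends only on $\Omega$ and $d_0$.
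Lifting paths shows that $\phi_x(\frac12\B)$ contains a ball $B(x,c)$.

\subsection{Outline of the proof}
Let $X$ be a Euclidean unit vector at a point $x$ with $\delta(x)=s^2$.
We compare it with vectors at depth about $s$, on the complex normal line through $x$.
\begin{enumerate}
\item The bound $H\geq-1$ makes normal segments long.
Going from depth $s$ to depth $s^2$ takes length at least $(\beta-o(1))\log\frac1s$, for some $\beta>0$.
\item Pseudoconvexity allows us to push a holomorphic disc tangent to $X$ in the complex normal direction.
This extends $X$ to a holomorphic vector field of norm at most $C|X|_g$, along a rectangle of size $s$ in the normal line.
\item By \eqref{eq:subharmonic}, the logarithm of this norm is strongly subharmonic.
It must drop by about $\kappa\beta^2\log\frac1s$ at some point of depth about $s$.
This gives \eqref{eq:main} with exponent $\kappa\beta^2$.
\item It follows that large $g$-balls have small Euclidean diameter near the boundary.
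This improves the first step to any $\beta<1$, and yields the sharp exponent.
\end{enumerate}

\section{Distance estimates}\label{sec:distance}

\noindent In this section, we show that $\log\delta$ is a Lipschitz function for $g$, up to a small error.

\subsection{A Harnack inequality}
The first lemma is the local form of a construction of K. Diederich and J. E. Fornæss \cite{DF}.

\begin{lemma}\label{lem:DF}
For each $\eta\in(0,1)$, there is $A_\eta\geq1$ with the following property.
For every $p\in\partial\Omega$, the function $\psi=-\big(\delta\,e^{-A_\eta|z-p|^2}\big)^\eta$ is plurisubharmonic and of class $\mathcal C^2$ on $\Omega\cap\{|z-p|<1/A_\eta\}$, and this set lies in $\U$.
\end{lemma}

\begin{proof}
Since $-\log\delta$ is plurisubharmonic, $\Levi_{-\delta}(X)\geq0$ on $\U$ whenever $\partial\delta(X)=0$.
Splitting an arbitrary vector into its tangential and normal parts gives $\Levi_{-\delta}(X)\geq-C|X||\partial\delta(X)|$.
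Set $u=-\log\delta+A|z-p|^2$ and $y=|\partial\delta(X)|/\delta$.
For $|z-p|<1/A$, one has
\[
\Levi_u(X)\geq y^2-Cy|X|+A|X|^2,\qquad|\partial u(X)|\leq y+|X| .
\]
If $A$ is large, then $\Levi_u\geq\eta|\partial u|^2$.
This says that $-e^{-\eta u}$ is plurisubharmonic.
\end{proof}

The next lemma is a variant of G. Liu's three circle theorem \cite{Liu}, with the same proof.

\begin{lemma}\label{lem:comparison}
Let $0<r\leq R$ and $a>\coth r$.
Assume that $B(x,2R)\subset\U$.
Let $\psi$ be a negative plurisubharmonic function of class $\mathcal C^2$ near $B(x,2R)$.
Then
\[
\min_{B(x,R)}|\psi|\geq\tfrac12e^{-aR}\min_{B(x,r)}|\psi| .
\]
\end{lemma}

\begin{proof}
Set $m=\min_{B(x,r)}|\psi|$, $\rho=d_g(x,\cdot)$ and $b(t)=-m(e^{-at}-e^{-2aR})$.
Then $b'>0$ and $b''=-ab'$.
Since $aR>1$, it suffices to prove that $\psi\leq b(\rho)$ on $B(x,2R)$.
This inequality holds where $\rho\leq r$ and where $\rho=2R$.

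Suppose that $\psi-b(\rho)$ has a positive maximum, at a point $y$ with $r<\rho(y)<2R$.
Let $\gamma$ be a unit speed minimising geodesic from $x$ to $y$, and let $e$ be its velocity at $y$.
For small $\tau>0$, the function $\tilde\rho=\tau+d_g(\gamma(\tau),\cdot)$ is smooth near $y$.
It is at least $\rho$, with equality at $y$, so $\psi-b(\tilde\rho)$ has a local maximum at $y$.

The field $J\dot\gamma$ is parallel and $H\geq-1$.
The index lemma thus gives $\Hess\tilde\rho\,(Je,Je)\leq\coth(\rho(y)-\tau)$, which is less than $a$ for small $\tau$.
On the other hand, $\Hess\psi(e,e)+\Hess\psi(Je,Je)=4\Levi_\psi(e)\geq0$.
Taking the trace of the Hessian of $\psi-b(\tilde\rho)$ over $e$ and $Je$, we obtain
\[
0\geq-b''-b'\Hess\tilde\rho\,(Je,Je)>0,
\]
which is a contradiction.
\end{proof}

Let $\frac12\leq\eta<1$, and let $r$, $R$, $a$ be as above.
Suppose that $B(x,2R)\subset\{|z-p|<1/A_\eta\}$ for some $p\in\partial\Omega$.
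The two lemmas then give
\begin{equation}\label{eq:harnack}
\min_{B(x,R)}\delta\geq\tfrac1{12}\,e^{-aR/\eta}\min_{B(x,r)}\delta .
\end{equation}

\subsection{Lengths of curves}
We fix a small radius $r_0>0$ with two properties, valid for all $x$ near the boundary.
First, $B(x,2r_0)\subset\phi_x(\frac12\B)$.
Second, $B(x,4r_0)\subset\{|z-p|<1/A_{1/2}\}$ for some $p\in\partial\Omega$, which is possible by \eqref{eq:euclid}.
We set
\[
\delta_*(x)=\min_{B(x,r_0)}\delta,\qquad\Lambda(x)=\min_{|X|=1}|X|_g(x).
\]

\begin{definition}
A number $\beta>0$ is \emph{admissible} if there are constants $C_\beta$ and $d_\beta>0$ such that every curve from $x$ to $y$ in $\{0<\delta<d_\beta\}$ has $g$-length at least
\[
\beta\log\frac{\delta_*(x)}{\delta_*(y)}-C_\beta .
\]
\end{definition}

\begin{proposition}\label{prop:admissible}
There exists an admissible number.
If $\Lambda(x)\to\infty$ as $\delta(x)\to0$, then every $\beta\in(0,1)$ is admissible.
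\end{proposition}

\begin{proof}
We apply \eqref{eq:harnack} with $\eta=\frac12$, $r=r_0$ and $R=2r_0$.
Near the boundary, it gives
\begin{equation}\label{eq:coarse}
d_g(x,y)\leq r_0\quad\Longrightarrow\quad\delta_*(y)\geq c\,\delta_*(x).
\end{equation}
Cutting a curve into pieces of length at most $r_0$ proves the first claim.

Assume now that $\Lambda\to\infty$.
Fix $\eta\in[\frac12,1)$ and $a>1$, and choose $r>r_0$ with $\coth r<a$.
For fixed $R\geq r$, the Euclidean diameter of $B(x,2R)$ tends to $0$ with $\delta(x)$.
Hence \eqref{eq:harnack} applies when $x$ is close enough to the boundary.
By \eqref{eq:coarse}, one has $\min_{B(x,r)}\delta\geq c_r\,\delta_*(x)$.
Therefore
\[
d_g(x,y)\leq R-r_0\quad\Longrightarrow\quad\log\frac{\delta_*(x)}{\delta_*(y)}\leq\frac{aR}\eta+C_r,
\]
where $C_r$ does not depend on $R$.
Cutting curves into pieces of length at most $R-r_0$ shows that $(R-r_0)/(aR/\eta+C_r)$ is admissible, as is every smaller positive number.
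This ratio is arbitrarily close to $1$ for suitable $a$, $\eta$ and $R$.
\end{proof}

\subsection{Comparison of $\delta$ and $\delta_*$}
The Harnack inequality controls $\delta_*$, but does not prevent $\delta$ from being much larger than $\delta_*$ on a small set.
We bound this defect using the volume form.
Set $v=\log\det(g_{i\bar j})$.
The form $i\partial\bar\partial v$ is minus the Ricci form, so $|\Levi_v(X)|\leq C|X|_g^2$.
By \eqref{eq:ahlfors} and \eqref{eq:euclid}, one has near the boundary
\begin{equation}\label{eq:volume}
-C\leq v\leq C+2n\log\frac1\delta .
\end{equation}

\begin{lemma}\label{lem:drop}
There is $T>0$ such that $v\big(x+T\delta_*(x)\nu(x)\big)\leq v(x)-1$ for all $x$ near the boundary.
\end{lemma}

\begin{proof}
Write $\phi=\phi_x$, $\nu=\nu(x)$ and $\delta_*=\delta_*(x)$.
Let $0<t\leq\varepsilon_0$, and set $F=\phi+t\nu$.
Since $\varepsilon_0$ is small, $F$ maps $\B$ into $\U$, and $\delta\circ F\geq t/2$.
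Applied to affine discs of $\B$, the estimate \eqref{eq:ahlfors} gives $|dF(Y)|_g\leq C|Y|$ on $\frac34\B$.
Since $dF=d\phi$, it follows from \eqref{eq:charts} that
\begin{equation}\label{eq:translate}
|X|_g(y+t\nu)\leq C|X|_g(y)\qquad\text{for all } y\in\phi(\tfrac34\B),\ X\in\C^n .
\end{equation}
Consequently, the function $j=v\circ F-v\circ\phi$ satisfies $j\leq C$ and $|\Delta j|\leq C$ on $\frac34\B$.

Choose $y_0\in B(x,r_0)$ with $\delta(y_0)=\delta_*$.
The segment $y_0-\sigma\nu$ reaches $\partial\Omega$ for some $\sigma\leq2\delta_*$.
By completeness, it leaves $B(x,2r_0)$ before then.
So there is a point $y\in B(x,2r_0)$ with $|\nu|_g(y)\geq r_0/(2\delta_*)$.
We write $y=\phi(\zeta)$ with $|\zeta|<\frac12$.

One has $|\nu|_g(y+t\nu)\leq C/t$.
Consider the eigenvalues of $g(y+t\nu)$ with respect to $g(y)$.
The smallest is at most $C(\delta_*/t)^2$, and the others are bounded by \eqref{eq:translate}.
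Hence $j(\zeta)\leq C-2\log(t/\delta_*)$.

The function $C-j$ is non-negative and has bounded Laplacian.
Harnack's inequality thus gives $j(0)\leq C-c\log(t/\delta_*)$ for $t\geq\delta_*$.
We take $t=T\delta_*$, with $T$ large.
\end{proof}

\begin{proposition}\label{prop:defect}
Near the boundary, $\delta_*\leq\delta\leq C\delta_*\log(1/\delta)$.
\end{proposition}

\begin{proof}
Set $x_0=x$ and $x_{i+1}=x_i+T\delta_*(x_i)\nu(x)$.
These points lie on a normal line, so $\nu(x_i)=\nu(x)$.
Let $N$ be the first index with $|x_N-x|>\delta(x)$.
It exists by Lemma~\ref{lem:drop} and \eqref{eq:volume}, which also give $N\leq C\log(1/\delta(x))$.

The segment from $x$ to $x+\delta(x)\nu(x)$ has bounded $g$-length, since $|\nu|_g\leq C/\delta$.
By \eqref{eq:coarse}, it follows that $\delta_*(x_i)\leq C\delta_*(x)$ for $i<N$.
Hence $\delta(x)<|x_N-x|\leq CN\delta_*(x)$.
\end{proof}

\section{Holomorphic discs near the boundary}\label{sec:discs}

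\noindent We wish to translate a holomorphic disc by complex multiples of the normal vector.
The obstacle is that the real tangent hyperplane of the boundary rotates along the disc.
For discs contained in a pseudoconvex boundary, E. Bedford and J. E. Fornæss \cite{BF} observed that the angle of rotation is harmonic, so that it can be undone.
For an arbitrary disc, we undo the rotation on the boundary circle only, and then apply the continuity principle.

\begin{proposition}\label{prop:extension}
There is $L>0$ with the following property.
Let $x$ be near the boundary, and set $s=\sqrt{\delta(x)}$, $\nu=\nu(x)$ and
\[
Q=\{w\in\C\mid Ls^2\leq\re w\leq2s,\ |\im w|\leq s\}.
\]
For every $X\neq0$, there is $\lambda\in\C$ with $|\lambda|\leq C|X|_g(x)$ such that, for all $w\in Q$, one has $x+w\nu\in\U$ and
\[
|X+w\lambda\nu|_g(x+w\nu)\leq C|X|_g(x).
\]
\end{proposition}

\begin{proof}
Restricting $\phi_x$ to a complex line gives an $\varepsilon_0$-Lipschitz holomorphic map $f\colon\bar\D\to\U$ with $f(0)=x$ and $f'(0)=\lambda_0X$, where $\lambda_0\geq c/|X|_g(x)$.
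The function $a=\langle\nu,\nu\circ f\rangle$ is $C\varepsilon_0$-Lipschitz, and $a(0)=1$.

Let $k$ be the holomorphic function on $\D$ whose imaginary part has boundary values $-\arg a$, normalised by $\re k(0)=0$.
Since the boundary values are Lipschitz, $k$ is continuous on $\bar\D$ and $|k|\leq C\varepsilon_0$.
As $\varepsilon_0$ is small, we may assume that $|k|\leq\frac1{10}$.
We may also assume that the function $e^ka$, which is real on $\partial\D$, is at least $\frac12$ there.

Consider the discs $f_t=f+te^k\nu$.
On $\partial\D$, the expansion \eqref{eq:taylor} gives
\[
\delta\circ f_t\geq\delta\circ f+\tfrac12\re t-C|t|^2\qquad\text{when }\re t\geq0\text{ and $|t|$ is small}.
\]
Let $E=\{t\in\C\mid\re t\geq C_1|t|^2\}$, a closed disc with $0$ on its boundary.
If $C_1$ is large, then $\delta\circ f_t\geq\delta\circ f$ on $\partial\D$ for all $t\in E$, and $\delta\circ f_t<4d_0$ on $\bar\D$.

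The set of $t\in E$ such that $f_t(\bar\D)\subset\Omega$ is open in $E$ and contains $0$.
For such $t$, the maximum principle for $-\log\delta$ gives $\delta\circ f_t\geq\min_{\partial\D}\delta\circ f>0$ on $\bar\D$.
This set is therefore closed as well.
Hence
\begin{equation}\label{eq:family}
f_t(\bar\D)\subset\U\qquad\text{for all } t\in E .
\end{equation}

Write $k(0)=i\theta$, so that $f_t(0)=x+te^{i\theta}\nu$.
We claim that $|\theta|\leq Cs$.
For small $s$, the two points $t=2C_1s^2\pm is$ belong to $E$.
For one of them, \eqref{eq:family} and \eqref{eq:taylor} give
\[
0<\delta(x+te^{i\theta}\nu)\leq Cs^2-s|\sin\theta| .
\]
This proves the claim.

Let $w\in Q$ and $t=we^{-i\theta}$.
Then $|t|^2\leq5s^2$ and $\re t\geq\re w-|w||\theta|\geq(L-C)s^2$.
So $t\in E$ if $L$ is large.
The disc $f_t$ is centred at $x+w\nu$, and $f_t'(0)=\lambda_0X+wk'(0)\nu$.
The result follows from \eqref{eq:ahlfors}, with $\lambda=k'(0)/\lambda_0$.
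\end{proof}

\section{Metric estimates}\label{sec:metric}

\noindent We now estimate the exponent
\[
\mu=\liminf_{\delta(x)\to0}\frac{\log\Lambda(x)}{\log(1/\delta(x))}.
\]
By \eqref{eq:euclid} and \eqref{eq:ahlfors}, one has $0\leq\mu\leq1$.

\begin{proposition}\label{prop:gain}
If $\beta$ is admissible, then $\mu\geq\min(\frac12,\kappa\beta^2)$.
\end{proposition}

\begin{proof}
Assume that $\mu<\frac12$, and let $x$ run through a sequence realising the lower limit.
The symbol $o(1)$ refers to this sequence.
Set $s=\sqrt{\delta(x)}$, $\ell=\log(1/s)$ and $\nu=\nu(x)$.
Choose $X$ with $|X|=1$ and $|X|_g(x)=\Lambda(x)$, so that $\log\Lambda(x)=(2\mu+o(1))\ell$.

Let $Q$ and $\lambda$ be given by Proposition~\ref{prop:extension}, and set $\xi(w)=X+w\lambda\nu$.
Since $\mu<\frac12$, one has $|w\lambda|\leq Cs\Lambda(x)=o(1)$ on $Q$.
Thus $|\xi|\geq\frac12$ on $Q$.
Define
\[
u(w)=\log\frac{C\Lambda(x)}{|\xi(w)|_g(x+w\nu)},\qquad q(w)=|\nu|_g^2(x+w\nu),
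\]
where $C$ is the constant of Proposition~\ref{prop:extension}.
These functions are smooth on $Q$.
That proposition and \eqref{eq:subharmonic} give
\begin{equation}\label{eq:super}
u\geq0,\qquad\Delta u\leq-\kappa q .
\end{equation}
We write $w=\sigma+iy$, and set $\sigma_0=s/\ell$ and $\sigma_1=\ell s^2$.
The proof goes in three steps.

\emph{Step 1: a lower bound for $q$.}
By \eqref{eq:taylor}, one has $\delta(x+w\nu)=\sigma+\mathcal O(s^2)$ on $Q$.
Proposition~\ref{prop:defect} then gives, uniformly in $|y|\leq s$,
\[
\delta_*\big(x+(\sigma_0+iy)\nu\big)\geq c\,s/\ell^2,\qquad\delta_*\big(x+(\sigma_1+iy)\nu\big)\leq C\ell s^2 .
\]
Since $\beta$ is admissible, the segment between these two points has length
\[
\int_{\sigma_1}^{\sigma_0}\sqrt{q(\sigma+iy)}\,d\sigma\geq(\beta-o(1))\,\ell .
\]
As $\int_{\sigma_1}^{\sigma_0}d\sigma/\sigma\leq\ell$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:mass}
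\int_{\sigma_1}^{\sigma_0}\sigma\,q(\sigma+iy)\,d\sigma\geq(\beta^2-o(1))\,\ell\qquad\text{uniformly in }|y|\leq s .
\end{equation}

\emph{Step 2: a lower bound for $u$.}
Set $\omega=\pi/(2s)$ and $\chi(y)=\frac\omega2\cos\omega y$.
This is a probability density on $[-s,s]$.
Let $\bar u(\sigma)$ and $\bar q(\sigma)$ be the means of $u$ and $q$ in the variable $y$, for this density.
Two integrations by parts give
\[
\int_{-s}^s\partial_y^2u\,\chi\,dy=\frac{\omega^2}2\big(u(\sigma+is)+u(\sigma-is)\big)-\omega^2\bar u\geq-\omega^2\bar u .
\]
It follows from \eqref{eq:super} that $-\bar u''+\omega^2\bar u\geq\kappa\bar q$ on $[Ls^2,2s]$, and that $\bar u\geq0$ at both endpoints.

Let $G$ be the Dirichlet Green function of $-\partial_\sigma^2+\omega^2$ on this interval.
It is non-negative, and for $\sigma_1\leq\sigma\leq\sigma_0$,
\[
G(\sigma_0,\sigma)=\frac{\sinh\big(\omega(\sigma-Ls^2)\big)}{\omega}\cdot\frac{\sinh\big(\omega(2s-\sigma_0)\big)}{\sinh\big(\omega(2s-Ls^2)\big)}\geq(1-o(1))\,\sigma .
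\]
By the maximum principle and \eqref{eq:mass},
\[
\bar u(\sigma_0)\geq\kappa\int_{\sigma_1}^{\sigma_0}G(\sigma_0,\sigma)\,\bar q(\sigma)\,d\sigma\geq(\kappa\beta^2-o(1))\,\ell .
\]

\emph{Step 3: conclusion.}
Choose $w=\sigma_0+iy\in Q$ with $u(w)\geq\bar u(\sigma_0)$, and set $x'=x+w\nu$.
Then $\log(1/\delta(x'))=(1+o(1))\ell$.
Since $|\xi(w)|\geq\frac12$, one has
\[
\log\Lambda(x')\leq\log\Lambda(x)-u(w)+C\leq(2\mu-\kappa\beta^2+o(1))\,\ell .
\]
The definition of $\mu$, applied to the sequence of points $x'$, gives $\mu\leq2\mu-\kappa\beta^2$.
This concludes the proof.
\end{proof}

\begin{thm}\label{thm:growth}
If $(\Omega,g)$ satisfies \Pk, then \eqref{eq:main} holds for every $\varepsilon>0$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:admissible}, some $\beta>0$ is admissible.
Proposition~\ref{prop:gain} then gives $\mu>0$, so that $\Lambda\to\infty$ at the boundary.
By Proposition~\ref{prop:admissible} again, every $\beta\in(0,1)$ is admissible.
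Since $\kappa\leq\frac12$, Proposition~\ref{prop:gain} now gives $\mu\geq\kappa$.
This proves \eqref{eq:main} near the boundary, and it holds elsewhere by compactness.
\end{proof}

\section{The extremal domains}\label{sec:examples}

\noindent For a real number $m\geq2$, consider the Thullen domain
\[
\Omega_m=\{(z,w)\in\C\times\C^{n-1}\mid|z|^m+|w|^2<1\}.
\]
The metric below is given by Calabi's ansatz.
When $n=2$, it is the Kähler--Einstein metric computed by J. Bland \cite{Bla86}.
We include the computation because the exact constants matter.

\begin{proposition}\label{prop:thullen}
The domain $\Omega_m$ carries a complete Kähler metric with
\[
-1\leq H\leq-\Big(\frac12+\frac1m\Big)\quad\text{and}\quad\bis\leq-\frac1m .
\]
\end{proposition}

\begin{proof}
Set $\tau_0=\frac{2(m+1)}{3m}\in(\frac23,1]$, $b=\tau_0^2(1-\tau_0)$ and $P(\tau)=\tau^2-\tau+b/\tau$.
Then $P(\tau_0)=0$ and $P'(\tau_0)=2/m$, and $0<P\leq\tau^2$ on $(\tau_0,\infty)$.
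Let $\tau\colon(-\infty,0)\to(\tau_0,\infty)$ be the solution of $\tau'=P(\tau)$ which blows up at $0$.
Let $F$ be a primitive of $\tau$.
On $\Omega_m\setminus\{z=0\}$, set
\[
\varphi=-\log(1-|w|^2),\qquad t=m\log|z|+\varphi,
\]
and consider the Kähler form
\[
i\partial\bar\partial F(t)=\tau\,i\partial\bar\partial\varphi+P(\tau)\,i\partial t\wedge\bar\partial t .
\]

Since $P'(\tau_0)=2/m$, the function $F-\tau_0t$ is analytic in $e^{2t/m}=|z|^2(1-|w|^2)^{-2/m}$ near $0$, with positive derivative.
The metric therefore extends smoothly across $\{z=0\}$.
It is complete, because $\log\tau+\varphi$ is proper and has bounded gradient.

The automorphisms of the ball in the variable $w$ lift to automorphisms of $\Omega_m$ which preserve $t$.
So it suffices to compute the curvature at $w=0$.
In the local coordinate $\xi=\frac m2\log z$, the potential is $F(\xi+\bar\xi+|w|^2+\frac12|w|^4+\cdots)$.
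Set $\varkappa=2b/\tau^3$.
In the unitary frame obtained by normalising $\partial_\xi$ and the $\partial_{w_a}$, the non-zero components of the curvature are, up to the Kähler symmetries,
\begin{gather*}
-R_{\xi\bar\xi\xi\bar\xi}=P''=2+\varkappa,\qquad -R_{\xi\bar\xi a\bar b}=(P/\tau)'\,\delta_{ab}=(1-\varkappa)\,\delta_{ab},\\
-R_{a\bar bc\bar d}=\frac{P+\tau}{\tau^2}(\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{cb})=\Big(1+\frac\varkappa2\Big)(\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{cb}).
\end{gather*}

Write $X=X'+X''$ for the splitting into $\xi$ and $w$ components.
Set $S(X,Y)=|X|_g^2|Y|_g^2+|\sum g_{i\bar j}X^i\bar{Y^j}|^2$.
The formulas above say that
\[
-R_{X\bar XY\bar Y}=(1-\varkappa)\,S(X,Y)+\tfrac32\varkappa\,\big(S(X',Y')+S(X'',Y'')\big).
\]
Here $0\leq\varkappa\leq\varkappa_0$, with $\varkappa_0=2b/\tau_0^3=\frac{m-2}{m+1}$.
For unit vectors, it follows that
\[
-R_{X\bar XY\bar Y}\geq1-\varkappa_0=\frac3{m+1},\qquad
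\frac{3(m+2)}{2(m+1)}=2-\frac{\varkappa_0}2\leq-R_{X\bar XX\bar X}\leq2+\varkappa_0=\frac{3m}{m+1}.
\]
The result follows by scaling the metric.
\end{proof}

\section{The boundary}\label{sec:boundary}

\noindent It remains to translate Theorem~\ref{thm:growth} into statements about $\partial\Omega$.

\begin{proof}[Proof of the Main Theorem]
Pseudoconvexity is Lemma~\ref{lem:psc}, and \eqref{eq:main} is Theorem~\ref{thm:growth}.
In this proof, constants may also depend on $\varepsilon$ and on the curve under consideration.

\emph{Order of contact.}
Let $\gamma$ be a holomorphic germ with $\gamma(0)=p\in\partial\Omega$.
Assume that $\gamma-p$ vanishes to order exactly $m$, and that $\delta\circ\gamma=\mathcal O(|\zeta|^N)$.
For a large constant $C_1$ and small $r>0$, the disc
\[
f_r(\zeta)=\gamma(r\zeta)+C_1r^N\nu(p),\qquad\zeta\in\D,
\]
lies in $\U$.
It satisfies $\delta\circ f_r\leq Cr^N$ and $|f_r'(\frac12)|\geq c\,r^m$.
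For $0<\varepsilon<\kappa$, the estimates \eqref{eq:ahlfors} and \eqref{eq:main} give $r^{m-N(\kappa-\varepsilon)}\leq C$.
Letting $r\to0$ and then $\varepsilon\to0$, we obtain $N/m\leq1/\kappa$.
This proves (1).

\emph{Strict pseudoconvexity.}
Let $\rho$ be a defining function of $\Omega$, negative inside, with the regularity of $\partial\Omega$.
Suppose that the Levi form at $p\in\partial\Omega$ vanishes on a complex tangent vector $X\neq0$.
For a suitable $c_2\in\C$, the curve $\gamma(\zeta)=p+\zeta X+c_2\zeta^2\nu(p)$ is such that $\rho\circ\gamma$ has no term of order at most $2$.
If $\rho$ is of class $\mathcal C^{2,\alpha}$, then $\rho\circ\gamma=\mathcal O(|\zeta|^{2+\alpha})$.
By (1), this forces $\kappa\leq\frac1{2+\alpha}$.

Assume now that $\rho$ is of class $\mathcal C^4$.
After adding a term $c_3\zeta^3\nu(p)$ to $\gamma$, we have $\rho\circ\gamma=\re(b\,\zeta^2\bar\zeta)+\mathcal O(|\zeta|^4)$ for some $b\in\C$.
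Pseudoconvexity gives $\Levi_\rho(Y)\geq-C|Y||\partial\rho(Y)|$ on $\partial\Omega$.
Hence, near $\partial\Omega$,
\[
\Levi_\rho(Y)\geq-C|Y||\partial\rho(Y)|-C|\rho||Y|^2 .
\]
Taking $Y=\gamma'$, we obtain $\Delta(\rho\circ\gamma)\geq-C|\zeta|^2$.
But $\Delta(\rho\circ\gamma)=8\re(b\zeta)+\mathcal O(|\zeta|^2)$, so $b=0$.
Thus $\gamma$ has order of contact at least $4$, and $\kappa\leq\frac14$.
This proves (2).

\emph{Subelliptic estimates.}
We use D. Catlin's criterion \cite[Theorem 2.2]{Cat}, which reads as follows.
Let $V$ be a neighbourhood of a boundary point $p$ of a smoothly bounded pseudoconvex domain.
Suppose that, for each small $\sigma>0$, there is a smooth plurisubharmonic function $\lambda_\sigma$ on $\bar\Omega\cap V$ with $|\lambda_\sigma|\leq1$ and $\Levi_{\lambda_\sigma}(X)\geq c\,\sigma^{-2\epsilon}|X|^2$ on $V\cap\{0\leq\delta\leq\sigma\}$.
Then a subelliptic estimate of order $\epsilon$ holds at $p$.

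For $V$ small, we take
\[
\lambda_\sigma(z)=\frac{v\big(z+\sigma\nu(p)\big)}{C\log(1/\sigma)} .
\]
Since $\delta(z+\sigma\nu(p))\geq\sigma/2$ on $\bar\Omega\cap V$, the bound \eqref{eq:volume} gives $|\lambda_\sigma|\leq1$ for large $C$.
On $\U$, the Ricci curvature is at most $-n\kappa$, so that $\Levi_v(X)\geq c|X|_g^2$.
In particular, $\lambda_\sigma$ is plurisubharmonic.
Where $\delta(z)\leq\sigma$, one has $\delta(z+\sigma\nu(p))\leq2\sigma$.
By \eqref{eq:main}, the criterion is thus met for every $\epsilon<\kappa$.
This proves (3).

\emph{Optimality.}
By Proposition~\ref{prop:thullen}, the domain $\Omega_m$ satisfies \Pk\ with $\kappa=1/m$.
At a boundary point $(0,w)$, the complex line in the $z$ direction has order of contact $m$.
So the bound in (1) is attained.
By the proof of (1), the exponent $\kappa$ in \eqref{eq:main} cannot be increased.
Finally, $\Omega_4$ has smooth boundary, $\Omega_{2+\alpha}$ has $\mathcal C^{2,\alpha}$ boundary, and neither is strictly pseudoconvex.
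\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:squeezing}]
The implication $(1)\Rightarrow(2)$ is known for $\mathcal C^2$ boundaries \cite{DGZ,DFW}.

Assume that (3) holds.
For any $h<1$, a constant multiple of the metric has $-1\leq H\leq-h$ near the boundary.
Then (1) follows from \eqref{eq:berger} and the Main Theorem.

For the remaining claims, we use the Bergman metric, following a standard argument.
Let $f\colon\Omega\to\B$ be injective and holomorphic, with $f(x)=0$ and $s\B\subset f(\Omega)$.
On the diagonal of $s\B$, the Bergman kernel of $f(\Omega)$ lies between those of $\B$ and of $s\B$.
By Montel's theorem, it converges to the kernel of $\B$ as $s\to1$, locally uniformly with all derivatives, and uniformly over all such $\Omega$ and $f$.

This has two consequences when $s$ is close to $1$.
First, a Bergman ball of fixed radius about $x$ is contained in the compact set $f^{-1}(\frac12\bar\B)$.
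If this holds for all $x$ near the boundary, the Bergman metric is complete.
Second, after a normalisation which depends only on $n$, the quantity $\|R-R^0\|_g(x)$ is arbitrarily small.
This proves $(2)\Rightarrow(3)$.

It also shows that if $s_\Omega\geq1-\varepsilon(n,\alpha)$ near the boundary, a multiple of the Bergman metric is complete and has $-1\leq H\leq-h$ there, for some $h>\frac12+\frac1{2+\alpha}$.
The last claim then follows from \eqref{eq:berger} and the Main Theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pinching}]
If $-1\leq H\leq-h$ near the boundary with $h>\frac12$, then \Pk\ holds with $\kappa=h-\frac12$, by \eqref{eq:berger}.
The Main Theorem gives strict pseudoconvexity in the stated ranges.
The converse follows from Corollary~\ref{cor:squeezing} by scaling the metric.
Proposition~\ref{prop:thullen}, with $m=4$ and $m=2+\alpha$, gives the counterexamples at the thresholds.
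\end{proof}

\end{document}
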